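\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\Qab{\mathbb{Q}^{\mathrm{ab}}}
\def\mm{\mathfrak{m}}
\def\ve{\varepsilon}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Small Mahler measure and large Galois groups]{Small Mahler Measure, Large Galois Groups, and Necklace Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible integer polynomial with small Mahler measure has a nearly symmetric Galois group. Identify two roots when their ratio or product is a root of unity, and let $n$ be the number of classes. If $n$ is large and the measure is at most $\exp(n^{1/2-\ve})$, then the group induced on the classes lies between $A_b^{\,a}$ and $S_b\wr S_a$, where $n=ab$ and $a$ is small. The exponent $1/2$ is best possible. For an arbitrary Galois group we prove a lower bound for the logarithmic measure which is sharp up to a factor $n^\ve$. We apply this to the necklace polynomials $M_d(x)$ and to $\Phi_d(x)-1$. For every large squarefree $d$, their only irreducible factors solvable by radicals are $x$ and the cyclotomic ones. For almost all odd squarefree $d$, the other factors have alternating or symmetric Galois group, once the symmetry $x\mapsto -x$ of $M_d(x)$ is removed.
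\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi_d(x)$ be the $d$th cyclotomic polynomial and let
\[
    M_d(x):=\frac1d\sum_{e\mid d}\mu(d/e)x^e
\]
be the $d$th necklace polynomial. Hyde \cite{Hy} discovered that $M_d(x)$ and $\Phi_d(x)-1$ have many cyclotomic factors, and explained them using Dirichlet characters. His factorizations also contain factors of another kind. For instance,
\begin{align*}
    10M_{10}(x)&=(x^3+x^2-1)\cdot\Phi_6\cdot\Phi_4\cdot\Phi_2\cdot\Phi_1\cdot x,\\
    21M_{21}(x)&=(x^{10}-x^6+x^4+x^2-1)\cdot\Phi_8\cdot\Phi_6\cdot\Phi_3\cdot\Phi_2\cdot\Phi_1\cdot x.
\end{align*}
The cubic has Galois group $S_3$. The factor of degree $10$ is a quintic in $x^2$. This quintic is irreducible modulo $2$ and has irreducible factors of degrees $2$ and $3$ modulo $7$, so its Galois group is $S_5$.

These examples suggest a dichotomy: a factor is either cyclotomic or has a Galois group about as large as possible. We prove such a dichotomy. Its cause is the small size of the coefficients, so it holds far beyond these two families.

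\subsection{Results}

We call an irreducible $f\in\ZZ[x]$ of positive degree \emph{non-cyclotomic} if its roots are neither $0$ nor roots of unity. The logarithmic Mahler measure of $f=c\prod(x-\alpha)$ is
\[
    \mm(f):=\log|c|+\sum_\alpha\log\max(1,|\alpha|).
\]
By Landau's inequality, $\mm(f)\le\frac12\log\sum c_i^2$ whenever $f$ divides a nonzero $\sum c_ix^i\in\ZZ[x]$.

Reciprocal polynomials and polynomials in $x^r$ have evident constraints on their Galois groups. To remove these, say that two roots $\alpha,\beta$ of $f$ are \emph{equivalent} if $\alpha/\beta$ or $\alpha\beta$ is a root of unity. The number $n$ of equivalence classes is the \emph{reduced degree} of $f$. The transitive group $G_f\le S_n$ which the Galois group induces on the classes is the \emph{reduced Galois group}. When no two distinct roots are equivalent, these are the usual degree and Galois group.

\begin{thm}\label{thm structure}
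Let $\ve>0$, and let $f$ be a non-cyclotomic irreducible polynomial whose reduced degree $n$ is sufficiently large in terms of $\ve$. If $\mm(f)\le n^{1/2-\ve}$, then there is a factorization $n=ab$ such that
\[
    A_b^{\,a}\le G_f\le S_b\wr S_a
    \qquad\text{and}\qquad
    a\le\min\big\{n^\ve\,\mm(f),\ (\log n)^{37}\,\mm(f)^2\big\}.
\]
\end{thm}

Here $S_b\wr S_a$ is the stabilizer of a partition into $a$ sets of size $b$. The wreath product accommodates polynomials such as $x^{2b}-2(x+1)^2$, which factor over a number field of small degree.

Our second result makes no assumption on the measure. For a finite group $G$, let $\alt(G)$ be the largest $m\ge5$ such that $A_m$ is a composition factor of $G$, and let $\alt(G)=1$ if there is no such $m$.

\begin{thm}\label{thm inequality}
For each $\ve>0$ there is a $c(\ve)>0$ such that every non-cyclotomic irreducible polynomial $f$ of reduced degree $n$ satisfies
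\[
    \mm(f)\ge c(\ve)\,\frac{n^{1-\ve}}{\alt(G_f)}.
\]
\end{thm}

The next corollary involves only the usual degree and Galois group.

\begin{cor}\label{cor primitive}
Let $\ve>0$, and let $f\in\ZZ[x]$ be irreducible, not a binomial, and of degree $n$ sufficiently large in terms of $\ve$. Then $f$ has Galois group $A_n$ or $S_n$ in each of the following cases:
\begin{enumerate}
    \item the Galois group of $f$ is primitive and $\mm(f)\le n^{1/2-\ve}$;
    \item $n$ is prime and $\mm(f)\le n^{1-\ve}$.
\end{enumerate}
\end{cor}

Thus \emph{every} irreducible polynomial of large prime degree $n$ with coefficients in $\{-1,0,1\}$ has Galois group $A_n$ or $S_n$.

\begin{example}
The exponents above are sharp. Let $\beta_1,\dots,\beta_m$ be the roots of $x^m-x-1$, which has Galois group $S_m$ \cite{Os}. Their multiplicative relations span a proper $S_m$-invariant subspace of $\QQ^m$ containing $(1,\dots,1)$, so they span just that line. Fix $j<m/2$ and let $f$ be the minimal polynomial of $\beta_1\cdots\beta_j$. Then $f$ has reduced degree $n=\binom mj$, and $G_f$ is $S_m$ acting on $j$-element subsets. Each $\beta_i$ has Weil height at most $1/m$, so for $m\geq 5$
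\[
    \mm(f)\le jn/m=jn/\alt(G_f).
\]
This matches Theorem \ref{thm inequality} up to $n^\ve$ for each fixed $j$. For $j=2$ we get a primitive group not containing $A_n$ with $\mm(f)<\sqrt{2n}$. Hence $1/2$ cannot be increased in Theorem \ref{thm structure} or Corollary \ref{cor primitive}.1. The solvable polynomials $(x+1)^n-2$ have $\mm(f)\le n$, so the exponent in Corollary \ref{cor primitive}.2 is also best possible.
\end{example}

We now return to Hyde's polynomials. Let $\tau(d)$ be the number of divisors of $d$, and let $g(d)$ be the greatest common divisor of the numbers $p-1$ with $p\mid d$ prime. If $d$ is squarefree, then $M_d(x)/x$ is a polynomial in $x^{g(d)}$, so its factors have reduced degree less than $d/g(d)$.

\begin{thm}\label{thm all}
There is an absolute constant $C$ with the following property. Let $d$ be squarefree and sufficiently large, and let $f$ be a non-cyclotomic irreducible factor of $M_d(x)$ or of $\Phi_d(x)-1$. Then $A_b^{\,a}\le G_f\le S_b\wr S_a$, where
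\begin{enumerate}
    \item $a\le(\log d)^C$ and $b\ge d/(g(d)(\log d)^C)$ if $f$ divides $M_d(x)$;
    \item $a\le(\tau(d)\log d)^C$ and $b\ge d/(\tau(d)\log d)^C$ if $f$ divides $\Phi_d(x)-1$.
\end{enumerate}
In particular, a root of $M_d(x)$ or $\Phi_d(x)-1$ is expressible by radicals only if it is $0$ or a root of unity.
\end{thm}

For typical $d$ the wreath product disappears. By \emph{almost all} we mean all outside a set of density zero. For odd $d$, define $R_d\in\ZZ[x]$ by $dM_d(x)=xR_d(x^2)$.

\begin{thm}\label{thm almost all}
\leavevmode
\begin{enumerate}
    \item For almost all odd squarefree $d$, every non-cyclotomic irreducible factor of $R_d(x)$ has Galois group $A_n$ or $S_n$, where $n$ is its degree.
    \item For almost all squarefree $d$, the same holds for every non-cyclotomic irreducible factor of $\Phi_d(x)-1$.
\end{enumerate}
\end{thm}

\begin{remark}
\leavevmode
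\begin{enumerate}
    \item If $d_0$ is the radical of $d$, then $dM_d(x)=d_0M_{d_0}(x^{d/d_0})$ and $\Phi_d(x)=\Phi_{d_0}(x^{d/d_0})$. Raising a root to a power does not change the reduced Galois group. So Theorem \ref{thm all} covers every $d$ with large radical, with $d_0$ in place of $d$ in the bounds.
    \item The theorems apply to each factor separately. We do not count the factors, and we do not decide between $A_n$ and $S_n$.
    \item Our proof of Theorem \ref{thm almost all}.1 does not extend to even $d$, because $dM_d(x)$ then has a large square factor modulo $2$.
\end{enumerate}
\end{remark}

\subsubsection{Independent conjugates}
The group $\overline\QQ^\times$ modulo roots of unity is a $\QQ$-vector space with a linear Galois action. A theorem of Amoroso and David implies that if $\mm(f)$ is small, then every linearly independent tuple of roots of $f$ has a large Galois orbit. We play this against the following theorem, which produces independent tuples with small orbits. Its proof uses the classification of finite simple groups.

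\begin{thm}\label{thm key}
For each $\delta>0$ there are constants $K$ and $b_0$ with the following property. Let a finite group $G$ act linearly on a $\QQ$-vector space, and let $B$ be an orbit. Suppose $B$ is partitioned into $b\ge b_0$ parts of size $w$, which $G$ permutes as a primitive group $P$. Then for some $k$ with $1/\delta\le k\le K$, there is a linearly independent $k$-tuple in $B$ whose $G$-orbit has at most $(w\,b^\delta\alt(P))^k$ elements.
\end{thm}

\subsection{Related work}

The study of the factors of $M_d(x)$ begins with \cite{Hy} and is continued in \cite{MM}. Both papers concern the cyclotomic factors.

The closest work to ours comes from Lehmer's problem. Amoroso and David \cite{AD} proved the height inequality on which we rely. By applying it to independent conjugates, they settled Lehmer's problem for $\alpha$ such that $\QQ(\alpha)/\QQ$ is Galois, and more generally when the degree of the normal closure is polynomial in $\deg\alpha$. Amoroso and Masser \cite{AM} obtained $h(\alpha)\ge c(\ve)(\deg\alpha)^{-\ve}$ in the Galois case. See \cite{Ak} for relative versions and \cite{Je} for an explicit one.

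From \cite{AD,AM} we take the idea of combining the Amoroso--David inequality with the bound for finite subgroups of $\mathrm{GL}_\rho(\QQ)$ and with the relative Dobrowolski bound. Those arguments bound the field generated by several conjugates by the whole splitting field, so they need a small Galois group. Theorem \ref{thm key} chooses the conjugates with care, and this allows us to treat every group.

Large Galois groups are known for special families such as trinomials \cite{Os,Ga}, and with high probability for random polynomials of large degree \cite{BV,BKK,BBK}. Theorem \ref{thm structure} instead applies to each individual polynomial of small measure.

Several auxiliary ideas below are borrowed. Lemma \ref{lem cube} combines the standard construction of pairwise independent variables from random subproducts with a Gram matrix estimate of the kind used in \cite{BDWY}. The use of inertia groups and Minkowski's theorem in Corollary \ref{cor criterion} is familiar from \cite{Os}. Writing a lacunary polynomial as $H(x,x^D)$ is a device of Schinzel \cite{Sc}. Large gaps between the prime factors of a typical integer, as in Lemma \ref{lem gap}, were studied by Erd\H{o}s \cite{Er}.

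\subsection{Organization}
Section \ref{sec groups} is pure group theory and proves Theorem \ref{thm key}. Section \ref{sec measure} derives Theorems \ref{thm structure} and \ref{thm inequality} and Corollary \ref{cor primitive}. The first parts of Theorems \ref{thm all} and \ref{thm almost all} are proved in Section \ref{sec neck}, and the second parts in Section \ref{sec cyclo}.

\section{Orbits of independent vectors}\label{sec groups}

We first collect some facts about finite groups. A finite subgroup of $\mathrm{GL}_\rho(\QQ)$ preserves a lattice, and by Minkowski's lemma it injects into $\mathrm{GL}_\rho(\FF_3)$. Hence
\begin{equation}\label{eqn mink}
    \text{an orbit of a finite group spanning a $\QQ$-space of dimension $\rho$ has size at most $3^{\rho^2}$.}
\end{equation}

For a nonabelian finite simple group $T$, let $\nu(T)$ be the least index of a proper subgroup. The classification, together with the known orders and minimal degrees \cite[\S\S5.1--5.3]{KL}, gives an absolute constant $C_0$ such that one of the following holds.
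\begin{enumerate}
    \item[(S1)] $T=A_m$ and $\nu(T)=m$.
    \item[(S2)] $T$ is classical with natural module $\FF_Q^D$, where $D\ge13$. Moreover $|T|\le Q^{D^2}$, $|\mathrm{Out}(T)|\le Q^D$, and $\nu(T)\ge Q^{D/2}$.
    \item[(S3)] $|T|\le\nu(T)^{C_0}$.
\end{enumerate}

For the rest of this section $G$, $B$, $P$, $b$, $w$ are as in Theorem \ref{thm key}, with $b\geq 2$, and $\Omega$ is the set of parts. For $Y\subseteq\Omega$, let $\rk(Y)$ be the dimension of the span of the parts in $Y$. Let $i(Y)$ be the index in $P$ of the pointwise stabilizer of $Y$.

If $\rk(Y)\ge k$, we may choose $k$ independent vectors from the parts in $Y$, and this tuple has a $G$-orbit of size at most $w^k\,i(Y)$. So we want sets $Y$ with large rank and small index. The next two lemmas construct them.

\begin{lemma}\label{lem cube}
Let $U$ be a transitive normal subgroup of $P$ and let $s\ge1$. If $\rk(\Omega)\ge4^s$, then there is a set $Y\subseteq\Omega$ with $\rk(Y)\ge2^s$ and $i(Y)\le b\,|U|^s$.
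\end{lemma}

\begin{proof}
Let $W$ be the real span of $B$ and let $\rho=\dim W$. With $x$ uniform in $B$, the formula $\rho\,\EE[\lambda(x)\lambda'(x)]$ defines a $G$-invariant inner product on the dual of $W$. The corresponding inner product on $W$ is $G$-invariant and satisfies
\[
    \EE\langle x,v\rangle^2=|v|^2/\rho\qquad(v\in W).
\]
Summing over an orthonormal basis gives $\EE|x|^2=1$. By transitivity, every element of $B$ is a unit vector. Hence $\EE\langle x,x'\rangle^2=1/\rho$ for independent uniform $x,x'\in B$.

Choose $\omega\in\Omega$ and $u_1,\dots,u_s\in U$ uniformly and independently. For $S\subseteq\{1,\dots,s\}$, let $u_S$ be the product of the $u_j$ with $j\in S$ in increasing order. Put $Y=\{u_S\omega\}_S$. An element of $P$ which fixes $\omega$ and commutes with each $u_j$ fixes $Y$ pointwise. Each $u_j$ has at most $|U|$ conjugates, so $i(Y)\le b|U|^s$.

The point $u_S\omega$ is uniform and independent of $(u_1,\dots,u_s)$. If $S\ne S'$, then some $u_j$ occurs exactly once in $u_{S'}u_S^{-1}$, so this element is uniform in $U$. As $U$ is transitive, $u_S\omega$ and $u_{S'}\omega$ are independent.

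Now choose $x_S$ uniformly in the part $u_S\omega$, independently for each $S$. The $2^s$ vectors $x_S$ are uniform in $B$ and pairwise independent. Thus
\[
    \EE\sum_{S\ne S'}\langle x_S,x_{S'}\rangle^2<4^s/\rho\le1.
\]
For some outcome, the Gram matrix of the $x_S$ therefore differs from the identity by a matrix of norm less than $1$. For that outcome the $x_S$ are linearly independent.
\end{proof}

\begin{lemma}\label{lem element}
Suppose $g\in P$ has prime power order $q$, and let $g^P$ be its conjugacy class. Then there is a set $Y\subseteq\Omega$ with $\rk(Y)\ge\varphi(q)$ and $i(Y)\le b\,|g^P|$.
\end{lemma}

\begin{proof}
Since $q$ is a prime power, $g$ has a cycle $Y$ of length $q$. An element which commutes with $g$ and fixes one point of $Y$ fixes all of $Y$. This gives the bound on $i(Y)$.

A lift of $g$ to $G$ acts on the span of the parts in $Y$ with finite order divisible by $q$. Some power of it acts with order exactly $q$, and so has a primitive $q$th root of unity as an eigenvalue. Its characteristic polynomial is rational, hence divisible by $\Phi_q(x)$.
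\end{proof}

\begin{lemma}\label{lem socle}
Suppose $U=T_1\times\dots\times T_r$ is a transitive subgroup of $P$, with each $T_j$ isomorphic to a nonabelian simple group $T$. Then $\nu(T)\le b$, $\nu(T)^r\le b^2$, and $r\le b$.
\end{lemma}

\begin{proof}
Renumber so that $T_1\cdots T_l$ is a minimal transitive subproduct, and let $H$ be a point stabilizer in $U$. By minimality, $T_j\not\le HT_1\cdots T_{j-1}$ for $j\le l$. So each step of the chain
\[
    H<HT_1<\dots<HT_1\cdots T_l=U
\]
has index at least $\nu(T)$, and $\nu(T)^l\le b$. The group $T_{l+1}\cdots T_r$ centralizes a transitive group, so it acts freely and $|T|^{r-l}\le b$. The claims follow, since $l\ge1$ and $\nu(T)\ge5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm key}]
We may assume $\delta<1$. It suffices to find $k\ge1/\delta$, bounded in terms of $\delta$, and $Y\subseteq\Omega$ such that
\begin{equation}\label{eqn goal}
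    \rk(Y)\ge k\qquad\text{and}\qquad i(Y)\le(b^\delta\alt(P))^k.
\end{equation}
Put $\lambda=\lceil11/\delta\rceil$ and fix a prime $t$ with
\begin{equation}\label{eqn t}
    2^{t-1}>(2\lambda t)^{2\lambda}.
\end{equation}
In particular $t-1>2\lambda$. Let $U$ be a minimal normal subgroup of $P$. It is transitive because $P$ is primitive. Either $U$ is abelian of order $b$, or $U=T^r$ as in Lemma \ref{lem socle}. In the second case $P$ permutes the simple factors. So an element $g$ of one factor $T$ satisfies $|g^P|\le b\,|g^{\mathrm{Aut}(T)}|$.

\emph{Case 1: $T=A_m$ with $m\ge t$.} Let $g$ be a $t$-cycle. It has at most $m^t$ conjugates under $\mathrm{Aut}(T)=S_m$. Lemma \ref{lem element} gives $Y$ with $\rk(Y)\ge t-1$ and
\[
    i(Y)\le b^2m^t\le b^3m^{t-1}.
\]
Since $m\le\alt(P)$, \eqref{eqn goal} holds with $k=t-1$.

\emph{Case 2: $T$ is as in {\rm(S2)} with $D\ge2t+2$.} Let $\widetilde T\le\mathrm{GL}_D(Q)$ be the quasisimple classical group whose quotient by scalars is $T$. It contains a copy of $\mathrm{SL}_t(Q)$ which fixes pointwise a subspace of codimension at most $2t$. This is clear in the linear case. In the other cases, let $\mathrm{SL}_t(Q)$ act on a dual pair of totally singular $t$-spaces, and trivially on their orthogonal complement. Being perfect, this group of isometries lies in $\widetilde T$. It contains no nontrivial scalar, so it embeds in $T$.

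The group $\mathrm{SL}_t(Q)$ has a cyclic subgroup of order $(Q^t-1)/(Q-1)\ge2^{t-1}$. Every prime factor of this number is equal to $t$ or congruent to $1$ modulo $t$. There are at most $2\lambda$ such primes up to $2\lambda t$. By \eqref{eqn t}, the number therefore has a prime power divisor $q>2\lambda t$.

Let $g\in\mathrm{SL}_t(Q)$ have order $q$. Its conjugates in $\widetilde T$ differ from the identity by matrices of rank at most $2t$, and there are at most $Q^{4tD}$ of these. Hence
\[
    |g^{\mathrm{Aut}(T)}|\le Q^{4tD+D}\le\nu(T)^{10t}\le b^{10t}.
\]
Lemma \ref{lem element} gives $Y$ with $\rk(Y)\ge q/2\ge\lambda t$ and $i(Y)\le b^{10t+2}\le b^{11t}$. So \eqref{eqn goal} holds with $k=\lambda t$.

\emph{Case 3: all other $U$.} If $U$ is nonabelian, then (S1)--(S3) give $|T|\le\nu(T)^{C_1}$ for some $C_1\geq 1$ depending only on $t$. By Lemma \ref{lem socle}, $|U|\le b^{2C_1}$. This also holds if $U$ is abelian. Fix $s$ with $1+2C_1s\le\delta2^s$. If $b_0$ is large, then $\rk(\Omega)\ge4^s$ by \eqref{eqn mink}. Lemma \ref{lem cube} now gives \eqref{eqn goal} with $k=2^s$.
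\end{proof}

In our application $P$ will be a section, that is, a quotient of a subgroup, of the Galois group. The last lemma of this section compares their alternating factors.

\begin{lemma}\label{lem section}
There is an absolute constant $C$ such that $\alt(H')\le C(\log3N)^2\alt(H)$ for every $H\le S_N$ and every section $H'$ of $H$.
\end{lemma}

\begin{proof}
Let $m=\alt(H')\ge5$. Then $A_m$ is a section of some composition factor $T$ of $H$. If $T$ is alternating we are done.

Otherwise, take a subgroup of $H$ which maps onto $T$, and stabilize the $N$ points one at a time. This gives a chain of subgroups with successive indices at most $N$. The first member that does not map onto $T$ shows that $\nu(T)\le N$. By (S2) and (S3),
\[
    \log(m!/2)\le\log|T|=O((\log N)^2).\qedhere
\]
\end{proof}

\section{Polynomials of small measure}\label{sec measure}

Let $h$ be the absolute logarithmic Weil height, so that $h(\alpha)=\mm(f)/\deg f$ for a root $\alpha$ of an irreducible $f$. We use two lower bounds for $h$. The first is due to Amoroso and David \cite{AD}, and we quote the explicit form of Amoroso and Viada \cite[Cor.~1.6]{AV}. The second is due to Amoroso and Zannier \cite{AZ}, and we quote the exponent of Amoroso and Delsinne \cite[Th.~1.3]{ADe}.

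\begin{thm}\label{thm heights}
\leavevmode
\begin{enumerate}
    \item If $\beta_1,\dots,\beta_k$ are multiplicatively independent elements of a number field of degree $D$, then
    \[
        h(\beta_1)\cdots h(\beta_k)\ge D^{-1}\big(1050k^5\log3D\big)^{-k^2(k+1)^2}.
    \]
    \item There is an absolute $c>0$ such that if $h(\alpha)\neq0$ and $\alpha$ has degree $D$ over the maximal abelian extension $\Qab$, then $h(\alpha)\ge cD^{-1}(\log2D)^{-4}$.
\end{enumerate}
\end{thm}

We also use two bounds of Mar\'oti \cite[Thm.~1.1, Cor.~1.1]{Ma}.

\begin{thm}\label{thm maroti}
Let $P\le S_b$ be primitive, with $b>24$.
\begin{enumerate}
    \item If $|P|\ge50\,b^{\sqrt b}$, then $P$ contains $A_b$.
    \item If $|P|\ge b^{1+\log_2b}$, then $b=\binom mj^r$ and $A_m^{\,r}\le P\le S_m\wr S_r$, acting on $r$-tuples of $j$-element subsets of an $m$-element set.
\end{enumerate}
\end{thm}

Fix a non-cyclotomic irreducible $f$ of reduced degree $n$. Let $V$ be $\overline\QQ^\times$ modulo roots of unity, viewed as a $\QQ$-vector space. Let $X\subseteq V$ be the image of the roots of $f$, and put $N=|X|$. The Galois group $G$ of $f$ acts linearly on the span of $X$ and transitively on $X$. The equivalence classes of roots correspond to the sets $X\cap\{v,-v\}$, so $N\in\{n,2n\}$. Conjugates have equal height, so elements of $X$ in different classes are not proportional.

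\begin{lemma}\label{lem orbit}
If some linearly independent $k$-tuple in $X$ has a $G$-orbit of size $D$, then
\[
    \mm(f)\ge c_k\,N\,D^{-1/k}(\log3N)^{-k(k+1)^2},
\]
where $c_k>0$ depends only on $k$.
\end{lemma}

\begin{proof}
Each $v\in X$ is the image of $s=\deg f/N$ roots of $f$. Let $\beta_v$ be their product. It has image $sv$ in $V$, so $h(\beta_v)=\mm(f)/N$. It is fixed by the stabilizer of $v$. The numbers $\beta_v$ attached to the tuple are thus multiplicatively independent and lie in a field of degree $D\le N^k$. Apply Theorem \ref{thm heights}.1.
\end{proof}

A \emph{block} of a transitive action is a nonempty set whose translates are pairwise equal or disjoint. Suppose $B'\subsetneq B$ are blocks with no block strictly between them. Then the stabilizer of $B$ is transitive on $B$, and it permutes the translates of $B'$ inside $B$ primitively.

\begin{lemma}\label{lem block}
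Let $B'\subsetneq B$ be such a pair of blocks in $X$, and let $P$ be the resulting primitive group. If $|B|/|B'|\ge b_0(\delta)$, then
\[
    \mm(f)\ge c(\delta)\,\frac{N^{1-3\delta}}{|B'|\alt(P)}
\]
for some $c(\delta)>0$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm key} to the stabilizer of $B$, which has index at most $N$ in $G$. Since $N\le N^{\delta k}$, the resulting $k$-tuple has a $G$-orbit of size at most $(|B'|N^{2\delta}\alt(P))^k$. As $k$ is bounded in terms of $\delta$, Lemma \ref{lem orbit} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm inequality}]
We may assume $\ve<1$. Put $\delta=\ve/4$, $k=\lceil1/\delta\rceil$, and $w_0=3^{k^2}$. If $N\le w_0$, apply Lemma \ref{lem orbit} to a single vector.

Otherwise, let $B$ be a block which is minimal subject to $|B|>w_0$. Let $B'$ be a maximal block properly contained in $B$, so that $|B'|\le w_0$.

Suppose first that $|B|/|B'|<b_0(\delta)$. By \eqref{eqn mink}, $B$ contains an independent $k$-tuple. Its orbit has size at most $N(w_0b_0)^k$, and Lemma \ref{lem orbit} gives $\mm(f)\ge c(\delta)N^{1-2\delta}$.

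In the remaining case, apply Lemma \ref{lem block}. The group $P$ is a section of the group induced by $G$ on $X$. That group is an extension of $G_f$ by a $2$-group. So Lemma \ref{lem section} gives $\alt(P)\le C(\log3N)^2\alt(G_f)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm structure}]
We may assume $\ve<1/2$. Let $\Delta$ be any block of $G_f$ which is minimal subject to having more than one element. It may consist of all the classes. Put $b=|\Delta|$ and $a=n/b$, and let $P$ be the primitive group induced on $\Delta$ by its stabilizer.

Two vectors from different classes in $\Delta$ are independent, and this pair has an orbit of size at most $2Nb$. Lemma \ref{lem orbit} with $k=2$ gives
\[
    \mm(f)^2\ge c_2^2\,\frac{N}{2b}\,(\log3N)^{-36}.
\]
Hence $a\le(\log n)^{37}\mm(f)^2$ for large $n$. In particular $b\ge n^\ve$.

We may therefore apply Lemma \ref{lem block} with $\delta=\ve/8$, taking $B'$ to be one class and $B$ the union of the classes in $\Delta$. For large $n$ it gives
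\[
    \alt(P)\ge n^{1-\ve/2}/\mm(f)\ge n^{1/2+\ve/2}.
\]
Then $|P|\ge\alt(P)!/2\ge50\,n^{\sqrt n}$, so $P$ contains $A_b$ by Theorem \ref{thm maroti}.1. Thus $b=\alt(P)$, and $a\le n^\ve\mm(f)$. Since $\Delta$ was an arbitrary minimal block, we have also shown that
\begin{equation}\label{eqn blocks}
    \text{every block of $G_f$ with more than one element has more than $\sqrt n$ elements.}
\end{equation}

The translates of $\Delta$ give $G_f\le S_b\wr S_a$. Let $\Gamma$ be the kernel of the action on these translates. Its index is at most $a!<b!/2$. So its image in $P$ is a nontrivial normal subgroup, and contains $A_b$. The commutator subgroup $\Gamma'$ is therefore a subdirect product in $A_b^{\,a}$.

A subdirect product of nonabelian simple groups is the full product if it surjects onto every pair of factors. Suppose $\Gamma'$ fails to surject onto some pair. By Goursat's lemma, its image there is the graph of an isomorphism. As $b>6$, this isomorphism is induced by a bijection between the two translates of $\Delta$. So two distinct classes have the same stabilizer in $\Gamma'$.

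Since $\Gamma'$ is normal, the classes with that stabilizer form a block of $G_f$. This block meets each translate of $\Delta$ at most once. It therefore has at most $a<\sqrt n$ elements, contradicting \eqref{eqn blocks}. Hence $\Gamma'=A_b^{\,a}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor primitive}]
In both cases the Galois group is primitive, so for a root $\alpha$ the only proper subfield of $\QQ(\alpha)$ is $\QQ$. As $n>2$, the field $\QQ(\alpha)$ is not cyclotomic, and its only roots of unity are $\pm1$. In particular $f$ is non-cyclotomic.

The equivalence classes are blocks. Suppose there is only one. Then $N\le2$, and primitivity forces $N=1$. So $\alpha^n$ is a root of unity times the norm of $\alpha$. It follows that $\alpha^n\in\QQ$ and $f$ is a binomial, contrary to hypothesis. Thus the classes are singletons and $G_f$ is the Galois group.

(1) In Theorem \ref{thm structure} we have $b>1$, so primitivity gives $a=1$.

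(2) Theorem \ref{thm inequality} gives $\alt(G_f)\ge c(\ve/2)n^{\ve/2}$, so $|G_f|\ge n^{1+\log_2n}$ for large $n$. By Theorem \ref{thm maroti}.2, $n=\binom mj^r$ and $G_f$ contains $A_m$. Every prime factor of $\binom mj$ is at most $m$, so $m=n$.
\end{proof}

For the applications we must control the reduced degree. Let $\alpha$ be a root of $f$, and let $D_\alpha$ be its degree over $\Qab$. By Theorem \ref{thm heights}.2,
\begin{equation}\label{eqn ab}
    D_\alpha\,h(\alpha)\ge(\log d)^{-5}\qquad\text{for all $d\ge\deg f$ larger than an absolute constant.}
\end{equation}
The roots of unity $\zeta$ for which $\zeta\alpha$ is conjugate to $\alpha$ over $\Qab$ form a finite group. Let $r_\alpha$ be its order. The group is the same for all $\Qab$-conjugates of $\alpha$, so each equivalence class contains at most $2r_\alpha$ of them. Therefore
\begin{equation}\label{eqn reduced}
    n\ge D_\alpha/(2r_\alpha).
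\end{equation}

The following criterion removes both the equivalence relation and the wreath product.

\begin{cor}\label{cor criterion}
Let $f$ be a monic non-cyclotomic irreducible polynomial of sufficiently large degree $n$, and let $\max(\log n,\mm(f))\le\Lambda\le n^{1/3}$. Suppose that
\begin{enumerate}
    \item[(i)] $\deg\gcd(f,f')<n/\Lambda^{39}$ in $\FF_\ell[x]$ for every prime $\ell$, and
    \item[(ii)] the set of roots of $f$ is stable under neither $z\mapsto1/z$ nor $z\mapsto-1/z$.
\end{enumerate}
Then the Galois group of $f$ is $A_n$ or $S_n$.
\end{cor}

\begin{proof}
Let $B$ be a block of roots other than the set of all roots. By Minkowski's theorem the Galois group is generated by inertia groups. So there are a prime $\mathfrak l$ of the splitting field and an element $\sigma$ of its inertia group which moves some translate of $B$. We may take this translate to be $B$. Put $f_B=\prod_{\alpha\in B}(x-\alpha)$. Then $f_Bf_{\sigma B}$ divides $f$, and $f_{\sigma B}\equiv f_B\bmod\mathfrak l$. So $f_B$ divides both $f$ and $f'$ modulo $\mathfrak l$. By (i),
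\begin{equation}\label{eqn small block}
    |B|<n/\Lambda^{39}.
\end{equation}

The $\Qab$-conjugates of a root form a block, of size at least $n/\Lambda^6$ by \eqref{eqn ab}. So $f$ is irreducible over $\Qab$.

Suppose $\alpha$ and $\zeta\alpha$ are roots, where $\zeta\ne1$ is a root of unity. Then the set of roots is stable under multiplication by $\zeta$. Hence $f$ is a polynomial in $x^\ell$ for some prime $\ell$, and $f'\equiv0\bmod\ell$. This contradicts (i).

Suppose $\alpha$ and $\zeta/\alpha$ are roots, where $\zeta$ is a root of unity. Then the set of roots is stable under $z\mapsto\zeta/z$. By complex conjugation it is stable under $z\mapsto\zeta^{-1}/z$, hence under multiplication by $\zeta^2$. So $\zeta=\pm1$, which contradicts (ii).

Thus the equivalence classes are singletons. Theorem \ref{thm structure} applies and gives $a\le\Lambda^{39}$. Now \eqref{eqn small block} forces $a=1$.
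\end{proof}

\section{Non-cyclotomic factors of \texorpdfstring{$M_d(x)$}{Md(x)}}\label{sec neck}

Write $F_d(x)=dM_d(x)$. Let $d$ be large and squarefree, and let $\alpha$ be a root of a non-cyclotomic irreducible factor $f$ of $F_d$. Then $d$ is not prime, so $g(d)<\sqrt d$. Landau's inequality gives $\mm(f)\le\log d$.

Every term of $F_d$ other than $x^d$ has degree at most $d/2$. So each root $z$ satisfies $|z|^{d/2}\le\tau(d)$, and $h(\alpha)\le2(\log d)/d$. Put $L=(\log d)^7$. By \eqref{eqn ab},
\begin{equation}\label{eqn neck degree}
    D_\alpha>d/L.
\end{equation}

\begin{lemma}\label{lem neck r}
Either $r_\alpha\le L^3$ or $r_\alpha$ divides $g(d)$.
\end{lemma}

\begin{proof}
Suppose $r=r_\alpha>L^3$. We have $F_d(\zeta\alpha)=0$ whenever $\zeta^r=1$. So the part of $F_d$ with exponents in any one residue class modulo $r$ vanishes at $\alpha$. By \eqref{eqn neck degree}, every divisor of $d$ is therefore congruent modulo $r$ to a divisor $d/u$ with $u<L$.

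In particular $d/u_0\equiv1\bmod r$ for some divisor $u_0<L$, and so $\gcd(r,d)$ divides $u_0$. Put $r'=r/\gcd(r,d)$, so that $r'>L^2$. The congruence $d/v\equiv d/u\bmod r$ implies $u\equiv v\bmod r'$. Hence
\begin{equation}\label{eqn congruent}
    \text{every divisor of $d$ is congruent modulo $r'$ to a divisor less than $L$.}
\end{equation}

It follows that $d$ has no divisor in $[L,L^2]$. So the product $m$ of the prime factors of $d$ below $L$ is itself below $L$, and the divisors of $d$ below $L$ are exactly the divisors of $m$. Write $d=mD$, and let $p$ be a prime factor of $D$. By \eqref{eqn congruent}, $p\equiv u$ and $pm\equiv u'$ modulo $r'$ for some divisors $u,u'$ of $m$. Since $um<L^2$, we get $um=u'$ and $u=1$. So every prime factor of $D$ is $1$ modulo $r'$.

Grouping the terms of $F_d$ by their exponents modulo $r'$ now gives $F_D(\alpha^u)=0$ for each $u\mid m$. Write $F_D(x)=x^D-Q(x)$, where $\deg Q<D/L^2$. Then $\alpha$ is a root of $Q(x)^m-Q(x^m)$. By \eqref{eqn neck degree}, this polynomial is zero.

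If $m>1$, comparing the largest multiplicities of nonzero roots in $Q(x)^m=Q(x^m)$ shows that $Q$ is a monomial. Then $\alpha$ is a root of unity, a contradiction. So $m=1$, whence $u_0=1$ and $r'=r$. Thus every prime factor of $d$ is $1$ modulo $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm all}.1]
By \eqref{eqn reduced}, \eqref{eqn neck degree}, and Lemma \ref{lem neck r}, the reduced degree of $f$ satisfies
\[
    n\ge\frac{d}{2g(d)L^4}\ge d^{1/3}.
\]
Since $\mm(f)\le\log d$, Theorem \ref{thm structure} applies and gives $a\le(\log d)^{39}$. The bound on $b=n/a$ follows. For large $d$ we have $b\ge5$, so $G_f$ is not solvable.
\end{proof}

To verify the hypotheses of Corollary \ref{cor criterion} we need upper bounds for the degrees of greatest common divisors. Let $k$ be a field and $w\ge1$ an integer. Grade $k[x,y]$ by giving $x$ weight $1$ and $y$ weight $w$. The \emph{leading form} and \emph{lowest form} of a nonzero polynomial are its homogeneous parts of largest and smallest weight.

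\begin{lemma}\label{lem elimination}
Let $D\ge1$ and $H,H_1\in k[x,y]$.
\begin{enumerate}
    \item If $H$ and $H_1$ have coprime leading forms of positive weights $u$ and $v$, then
    \[
        \deg\gcd\big(H(x,x^D),H_1(x,x^D)\big)\le uv/w.
    \]
    \item Suppose $H$ has leading form $y^s-x^{sw}$ and lowest form $\pm x$. Put $F(x)=H(x,x^D)$ and let $\xi\in k^\times$. Then at most $2s^2w$ elements $z\in k^\times$ satisfy $F(z)=F(\xi/z)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The leading forms are a regular sequence. The quotient of $k[x,y]$ by them has Hilbert series $(1-t^u)(1-t^v)/((1-t)(1-t^w))$, and so has dimension $uv/w$. By induction on the weight, monomials which span this quotient also span $k[x,y]/(H,H_1)$. The ring $k[x]/(H(x,x^D),H_1(x,x^D))$ is a further quotient.

(2) Apply (1) with $H_1=x^{sw}y^sH(\xi/x,\xi^D/y)$. Its leading form is a nonzero multiple of $x^{sw-1}y^s$.
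\end{proof}

We use this lemma at a large gap between the prime factors of $d$. For a prime $p\mid d$, let $m_p$ be the product of the primes less than $p$ which divide $d$. Call $p$ a \emph{gap prime} of $d$ if $p$ is odd, $p$ is not the largest prime factor of $d$, and
\[
    p>m_p(\log d)^{150}.
\]

\begin{lemma}\label{lem gap}
Almost all $d$ have the following property: for every prime $\ell$ there is a gap prime $p$ of $d$ such that $\ell$ does not divide $(p-1)/2$.
\end{lemma}

\begin{proof}
Let $d$ be uniform in $[1,Z]$, with $Z\to\infty$. Fix integers $J$ and $T\ge6$. Put $z_0=(\log Z)^{150}$ and $z_j=z_{j-1}^T$ for $1\le j\le J$. With probability $1-o(1)$, $d$ has a prime factor larger than $z_J^5$.

Since $z_J^5=Z^{o(1)}$, the Kubilius model \cite[Ch.~3]{El} applies. It says that the set of primes $p\le z_J^5$ dividing $d$ is within total variation distance $o(1)$ of a random set $\mathcal S$ which contains each such $p$ independently with probability $1/p$. We work with $\mathcal S$.

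The logarithm of the product of the members of $\mathcal S$ up to $z$ has mean $\log z+O(1)$. By Markov's inequality, the following holds with probability at least $1-6J/T$: for every $1\le j\le J$, the members up to $z_{j-1}^5$ have product at most $z_j$. Call this event $E$.

Let $E_j$ be the event that
\begin{itemize}
    \item the members of $\mathcal S$ in $(z_{j-1}^5,z_j]$ have product at most $z_j^2$, and
    \item $\mathcal S$ has exactly one member $p_j$ in $(z_j,z_j^5]$, with $p_j>z_j^4$ and $p_j\equiv3\bmod4$.
\end{itemize}
The events $E_j$ are independent. By Markov's inequality and Mertens' estimates, each has probability at least $\frac12\cdot\frac15\cdot\frac12\log\frac54-o(1)$. If $E$ and $E_j$ occur, then the members below $p_j$ have product at most $z_j^3<p_j/z_0$. Thus $p_j$ satisfies the inequality defining a gap prime.

Condition on the set of $j$ for which $E_j$ occurs, and suppose it has at least $k$ elements. The corresponding $p_j$ are independent. Each is distributed on the primes $p\equiv3\bmod4$ in $(z_j^4,z_j^5]$ with weights proportional to $1/(p-1)$. For an odd prime $\ell\le z_j$, the probability that $\ell\mid p_j-1$ is at most $\min(2/3,C/\ell)$ with $C$ absolute. This follows from the Brun--Titchmarsh inequality, together with Mertens' theorem in progressions for bounded $\ell$.

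An odd prime dividing all the $p_j-1$ is at most $z_j$ for each index $j$ but the first. So the probability that such a prime exists is at most
\[
    \sum_\ell\min(2/3,C/\ell)^{k-1},
\]
which tends to $0$ as $k\to\infty$. The prime $\ell=2$ divides no $(p_j-1)/2$. Choosing first $k$, then $J$, and then $T$ large makes the total probability of failure arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm almost all}.1]
Let $d$ be large, odd, squarefree, and as in Lemma \ref{lem gap}. Let $f$ now be a monic non-cyclotomic irreducible factor of $R_d$, of degree $n$. Then $n>d/(2L)$ by \eqref{eqn neck degree}, and $\mm(f)\le\log d$. We check Corollary \ref{cor criterion} with $\Lambda=\log d$.

For a gap prime $p$, put $m=m_p$, $D=d/m$, and $w=D/p$. Note that $w>1$. Any polynomial $c_0+\sum_{e\mid d}c_ex^e$ can be written as $H(x,x^D)$ by replacing $x^{uD}$ with $y^u$ for each $u\mid m$. Each remaining divisor $e$ omits a prime factor of $D$, so $e\le d/p$. Thus $H$ has weight at most $d/p=mw$, and its part of this weight is
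\[
    c_dy^m+c_{d/p}x^{d/p}.
\]
By Lemma \ref{lem elimination}.1, two such polynomials over a field, with coefficients $c_e$ and $c_e'$, satisfy
\begin{equation}\label{eqn det}
    c_dc'_{d/p}-c'_dc_{d/p}\ne0\quad\Longrightarrow\quad\deg\gcd\le dm/p.
\end{equation}
This implication holds for any squarefree $d$ and any prime $p\mid d$.

For the polynomial $F_d$, the leading form of $H$ is $y^m-x^{mw}$ and its lowest form is $\pm x$. Suppose the roots of $f$ were stable under $z\mapsto\pm1/z$, and choose $\xi$ with $\xi^2=\pm1$ accordingly. Then the $2n$ roots $z$ of $f(x^2)$ would satisfy $F_d(z)=F_d(\xi/z)=0$. Lemma \ref{lem elimination}.2 would give $n\le dm/p<d/(\log d)^{150}$, which is false. This proves (ii).

For (i), fix a prime $\ell$ and choose a gap prime $p$ with $\ell\nmid(p-1)/2$. Put
\[
    F_d^\sharp(x):=x^3R_d'(x^2)=\sum_{e\mid d}\mu(d/e)\,\frac{e-1}2\,x^e.
\]
In $\FF_\ell[x]$ we have $\deg\gcd(f,f')\le\deg\gcd(F_d,F_d^\sharp)$. It suffices to bound the right side by $dm/p$.

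If $\ell\nmid d$, this follows from \eqref{eqn det}, because the determinant is $\frac dp\cdot\frac{p-1}2$.

If $\ell\mid d$, then $\ell$ is odd. Put $d'=d/\ell$. We have $F_d(x)=F_{d'}(x^\ell)-F_{d'}(x)$ and $2F_d^\sharp=xF_d'-F_d$. So in $\FF_\ell[x]$,
\[
    F_d=\prod_{c\in\FF_\ell}(F_{d'}-c),\qquad\gcd(F_d,F_d^\sharp)=\gcd(F_d,xF_{d'}').
\]
The polynomial $xF_{d'}'$ is nonzero, since its linear coefficient is $\pm1$. If $\ell\ge p$, its degree is at most $d/p$ and we are done. If $\ell<p$, apply \eqref{eqn det} for $d'$ to $F_{d'}-c$ and $xF_{d'}'$. The determinant is $\frac{d'}p(p-1)\ne0$. Summing over $c$ bounds the degree by $\ell\cdot d'm/p=dm/p$.
\end{proof}

\section{Non-cyclotomic factors of \texorpdfstring{$\Phi_d(x)-1$}{Phid(x) - 1}}\label{sec cyclo}

We follow the same steps as in Section \ref{sec neck}, beginning with a height bound.

\begin{lemma}\label{lem cyclo height}
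If $m>1$ and $\Phi_m(\beta)$ is a root of unity, then $h(\beta)\le\tau(m)^2\log(2m)/m$.
\end{lemma}

\begin{proof}
The number $\beta$ is an algebraic integer, and each conjugate $z$ has $|\Phi_m(z)|=1$. It suffices to bound $\log|z|$, and we may assume $\log|z|\ge1/m$. The product formula for $\Phi_m$ gives
\[
    \varphi(m)\log|z|=-\sum_{e\mid m}\mu(m/e)\log|1-z^{-e}|\le-\tau(m)\log(1-|z|^{-1})\le\tau(m)\log(2m).
\]
Finally, $m/\varphi(m)\le\tau(m)$.
\end{proof}

Let $d$ be large and squarefree, and let $\alpha$ be a root of a monic non-cyclotomic irreducible factor $f$ of $\Phi_d(x)-1$. In this section put $L=(\tau(d)\log d)^7$, so that $L=d^{o(1)}$. Lemma \ref{lem cyclo height} and \eqref{eqn ab} give
\begin{equation}\label{eqn cyclo degree}
    \mm(f)\le\tau(d)^2\log(2d),\qquad D_\alpha>d/L,\qquad h(\alpha)\ge\frac1{d(\log d)^5}.
\end{equation}

\begin{lemma}\label{lem cyclo r}
We have $r_\alpha\le L^3$.
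\end{lemma}

\begin{proof}
Put $r=r_\alpha$, $s=\gcd(r,d)$, and $m=d/s$. We have $\Phi_d(\zeta\alpha)=1$ whenever $\zeta^r=1$.

We first bound $s$. For $u\mid s$, let $\zeta_u$ be the product of $e^{2\pi i/\ell}$ over the primes $\ell\mid u$. From $\Phi_d(x)=\prod_{v\mid s}\Phi_m(x^v)^{\mu(s/v)}$ we obtain
\[
    \prod_{u\mid s}\Phi_d(\zeta_ux)^{\mu(u)}=\prod_{u\mid s}\Phi_m(\zeta_ux)^{\mu(u)\mu(s)}.
\]
Indeed, if $v$ has a prime factor $\ell$, then for $\ell\nmid u$ its contributions at $u$ and $\ell u$ cancel. The left side equals $1$ at $x=\alpha$. The right side is not constant, because the zeros of $\Phi_m(\zeta_ux)$ are roots of unity of order $mu$. So $\alpha$ is a root of a nonzero polynomial over $\Qab$ of degree at most $\tau(d)m$. By \eqref{eqn cyclo degree}, $s<\tau(d)L$. In particular $m>1$.

Next, the $r$th power of a primitive $d$th root of unity has order $m$. Hence
\[
    \prod_{\zeta^r=1}\Phi_d(\zeta x)=\pm\Phi_m(x^r)^{\varphi(s)}.
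\]
So $\Phi_m(\alpha^r)$ is a root of unity, and Lemma \ref{lem cyclo height} gives $r\,h(\alpha)\le s\,\tau(d)^2\log(2d)/d$. By \eqref{eqn cyclo degree}, $r\le sL\le L^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm all}.2]
By \eqref{eqn reduced}, \eqref{eqn cyclo degree}, and Lemma \ref{lem cyclo r}, the reduced degree of $f$ is at least $d/(2L^4)$. Also $\mm(f)\le L=d^{o(1)}$. Theorem \ref{thm structure} applies and gives $a\le L^2(\log d)^{37}$. The bound on $b$ follows, and $G_f$ is not solvable since $b\ge5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm almost all}.2]
Almost all $d$ have a gap prime $p$ by Lemma \ref{lem gap}, and almost all satisfy $\tau(d)\le\log d$ by the Hardy--Ramanujan theorem. Assume both. Let $n=\deg f$ and $\Lambda=2(\log d)^3$. By \eqref{eqn cyclo degree}, $\mm(f)\le\Lambda$ and $n/\Lambda^{39}>d/(\log d)^{132}$ for large $d$. We check Corollary \ref{cor criterion}.

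Put $m=m_p$, $D=d/m$, $s=\varphi(m)$, and $w=D-\varphi(D)$. Since $D$ is composite, $w\ge2$. All prime factors of $D$ are at least $p$, so $w\le D\tau(d)/p$. Therefore
\begin{equation}\label{eqn sw}
    s^2w\le d\,\tau(d)\,m/p<d/(\log d)^{149}.
\end{equation}

The polynomial $\Psi(x)=\Phi_m(x^D)/\Phi_d(x)$ is monic of degree $E=sw$. The coefficients of $x$ and of $x^{\varphi(d)-1}$ in $\Phi_d$ both equal $-\mu(d)$. So the two highest terms of $\Psi$ are $x^E+\mu(d)x^{E-1}$, and its two lowest terms are $\Phi_m(0)(1+\mu(d)x)$. Set
\[
    H(x,y)=\Phi_m(y)-\Psi(x),\qquad F(x)=H(x,x^D)=\Psi(x)(\Phi_d(x)-1).
\]
Then $f$ divides $F$. Giving $y$ weight $w$, the leading form of $H$ is $y^s-x^{sw}$ and its lowest form is $\pm x$. Since $n>2s^2w$, Lemma \ref{lem elimination}.2 gives (ii).

For (i), let
\[
    H_1=x\frac{\partial H}{\partial x}+Dy\frac{\partial H}{\partial y}-sD\,H,
\]
so that $H_1(x,x^D)=xF'(x)-sDF(x)$. The term $y^s$ cancels in $H_1$. Since $sD-E=\varphi(d)$ and $w\ge2$,
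\[
    H_1=\varphi(d)\,x^E+\mu(d)(\varphi(d)+1)\,x^{E-1}+(\text{terms of weight at most }E-2).
\]
The two displayed coefficients are coprime. So modulo any prime $\ell$, the leading form of $H_1$ is a nonzero multiple of $x^E$ or of $x^{E-1}$, and it is coprime to $y^s-x^E$. Lemma \ref{lem elimination}.1 now gives, in $\FF_\ell[x]$,
\[
    \deg\gcd(f,f')\le\deg\gcd(F,xF')\le E^2/w=s^2w.
\]
Together with \eqref{eqn sw}, this proves (i).
\end{proof}

\end{document}
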